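# Many nodal domains on arithmetic hyperbolic manifolds of every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hoffmann-Ostenhof conjectured that every closed Riemannian manifold has Laplace eigenfunctions with arbitrarily many nodal domains. We prove this for all closed arithmetic hyperbolic manifolds of simplest type, hence for all closed arithmetic hyperbolic manifolds of even dimension. In odd dimension $n\ge3$ we obtain $\lambda^{n-2/(n-1)-\varepsilon}$ nodal domains at frequency $\lambda$, while Courant's upper bound is $O(\lambda^n)$. The results are unconditional and require no symmetry.

## 1. Introduction

Let $M$ be a closed Riemannian $n$-manifold and $u$ a real solution of $-\Delta u=\lambda^2u$. Its *nodal domains* are the components of $\{u\ne0\}$. By Courant's theorem there are $O(\lambda^n)$ of them, and random wave models predict this order of magnitude in negative curvature (see [BS, NS] for $n=2$). Hoffmann-Ostenhof conjectured that on every $M$ their number is unbounded along some sequence of eigenfunctions; see [JZ1, §1.2].

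**Previous results.** The known results in negative curvature concern surfaces with a reflection. They count sign changes on the mirror and then use two-dimensional topology.

- On the modular surface, Ghosh, Reznikov and Sarnak [GRS1] obtained $\lambda^{1/12-\varepsilon}$ domains meeting a compact segment, assuming the Lindelöf hypothesis. Jung [Ju] obtained $\lambda^{1/8-\varepsilon}$ for almost all even Hecke–Maass forms, and Zenz [Zen] recently obtained $\lambda^{1/6-\varepsilon}$ for all of them.
- On closed congruence surfaces with a reflection, a power lower bound is known under Lindelöf [GRS2]. Divergence is known unconditionally, by the method of Jang and Jung [JJ].
- On closed negatively curved surfaces with a separating reflection, Jung and Zelditch [JZ1] proved divergence along a density one subsequence. Zelditch [Zel] made this quantitative, with a small power of $\log\lambda$.

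To our knowledge, the conjecture was not known for any closed negatively curved manifold of dimension at least three. There are also 3-manifolds on which almost all eigenfunctions have just two nodal domains [JZ2].

**New results.** An arithmetic hyperbolic manifold is *of simplest type* if it comes from a quadratic form, as in §2. Closed examples exist in every dimension, and in even dimension every arithmetic hyperbolic manifold is of this type [VS]. For $n\ge3$ put
$$\delta_n=n-\frac2{n-1}\quad(n\text{ odd}),\qquad \delta_n=n-1-\frac1{n-1}\quad(n\text{ even}).$$
Thus $\delta_3=2$, $\delta_4=8/3$ and $\delta_5=9/2$.

**Theorem 1.** *Let $M$ be a closed arithmetic hyperbolic $n$-manifold of simplest type, $n\ge3$, and let $\varepsilon>0$. There is $C$ such that, for every large $T$, some real eigenfunction with $T/C\le\lambda\le CT$ has at least $\lambda^{\delta_n-\varepsilon}$ nodal domains, each contained in a ball of radius $C/\lambda$.*

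**Theorem 2.** *Let $M$ be any closed arithmetic hyperbolic surface and $W\subset M$ a nonempty open set. There is $C$ such that, for every large $T$, some real eigenfunction with $T/C\le\lambda\le CT$ has at least $C^{-1}\log\lambda$ nodal domains contained in $W$.*

Like the conjecture, these theorems concern some sequence of eigenfunctions. We make no claim about almost all eigenfunctions.

**Method.** Chatzakos, Frot and Raulf [CFR] disprove small-scale equidistribution by combining two facts. Theta lifts are large at rational points $z$ [RS, Do, BM]. By Selberg's mean value property, the value $u(z)$ determines the averages of $u$ around $z$.

We use the same idea to control signs. The radial part of $u$ about $z$ is $u(z)\varphi_\lambda$, and the spherical function $\varphi_\lambda$ changes sign within a wavelength. If the radial part dominates, it traps a nodal domain, like the barrier of Nazarov and Sodin [NS].

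We must therefore show that the nonradial part is small, and that one eigenfunction is large at very many rational points. For the first task we estimate a theta kernel on a Siegel set, a device used for sup-norms by Khayutin and Steiner [KS]. For the second we use Hecke operators.

## 2. Rational points

Let $F$ be a totally real field of degree $d$, with integers $\mathcal O$, norm $\mathrm N$ and embeddings $\sigma_1,\dots,\sigma_d$. Let $q(w)=(w,w)$ be an anisotropic quadratic form on $V=F^{n+1}$. Put $V_i=V\otimes_{\sigma_i}\mathbb R$, and assume that $q$ has signature $(1,n)$ on $V_1$ and is positive definite on the other $V_i$. Let $\mathbb H^n$ be one sheet of $\{q=1\}\subset V_1$.

Fix an $\mathcal O$-lattice $L$ with $(L,L)\subset\mathcal O$. The group $\Gamma_L$ of isometries of $L$ preserving $\mathbb H^n$ is cocompact. The closed manifolds of simplest type are the quotients $M=\Gamma\backslash\mathbb H^n$ with $\Gamma$ torsion-free and commensurable with some $\Gamma_L$. Until §7 we assume $\Gamma\subset\Gamma_L$. Implied constants depend only on the fixed data, and $c>0$ may change from line to line.

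Call $v\in V$ *positive* if it is a positive multiple in $V_1$ of a point $[v]\in\mathbb H^n$. Put $H(v)=(\mathrm Nq(v))^{1/2}$. Fix a positive $v_0\in L$, and write $m_0=q(v_0)$ and $x_0=[v_0]$.

Choose a positive integer $N_0$ such that $R=\mathcal O[1/N_0]$ is a principal ideal domain, $2m_0\operatorname{disc}F\in R^\times$, and $RL$ is self-dual over $R$. Let $S$ consist of the real places and the primes dividing $N_0$. The map $(s,h)\mapsto shv_0$ on $\mathcal O_{\mathfrak p}^\times\times O(L_{\mathfrak p})$ is a submersion. After replacing $N_0$ by a power, we therefore have
$$v_0+N_0L_{\mathfrak p}\subset\mathcal O_{\mathfrak p}^\times\, O(L_{\mathfrak p})\,v_0\qquad(\mathfrak p\mid N_0).\tag{1}$$

Let $\mathcal V$ be the set of positive $v\in v_0+N_0L$ that are primitive in $RL$. Put $\mathcal V_\ell=\{v\in\mathcal V:q(v)=\ell m_0\}$. By (1), $Fv\cap L=\mathfrak av$ for a fractional ideal $\mathfrak a$ independent of $v\in\mathcal V$.

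For $x\in\mathbb H^n$ and $w=(w^{(i)})\in\bigoplus V_i$, write $w^{(1)}=w_0x+w'$ with $w'\perp x$, and set $|w'|^2=-q(w')$. For $U>0$ define
$$\|w\|_{x,U}^2=U^{-2}w_0^2+|w'|^2+\sum_{i\ge2}q(w^{(i)}).$$
By cocompactness, the Euclidean lattices $(L,\|\cdot\|_{x,1})$ form a compact family.

For $v\in\mathcal V$, let $L^v$ be the orthogonal projection of $L$ to $v^\perp$, with norm $\|w\|^2=\sum_i|\sigma_iq(w)|$. It has $\mathbb Z$-rank $nd$. Put
$$\mu(v)=\min_{0\ne w\in L^v}\|w\|^d,\qquad\vartheta_v(Y)=\sum_{0\ne w\in L^v}\exp(-cY^{2/d}\|w\|^2).$$

**Lemma 1.** *Let $v\in\mathcal V$, $H=H(v)$ and $\mu=\mu(v)$.*

*(a) We have $\mu\ge1/H$, and $\vartheta_v(Y)\ll\min\{(Y\mu)^{-n},H/Y\}$ for $Y\gg1$.*

*(b) If $v'\in L$ is positive and $[v']\ne[v]$, then $\sinh\operatorname{dist}([v],[v'])\gg\mu/H(v')$.*

*Proof.* (a) If $w\ne0$ is the projection of $z\in L$, then $q(v)q(w)=q(v)q(z)-(v,z)^2$ is a nonzero element of $\mathcal O$. By the AM–GM inequality, $\|w\|^d\ge|\mathrm Nq(w)|^{1/2}\ge1/H$.

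By packing, $L^v$ has $O((r^d/\mu)^n)$ nonzero vectors of length at most $r$. This gives the first bound for $\vartheta_v$.

Let $r_1\le\dots\le r_{nd}$ be the successive minima of $L^v$. Since $\mathfrak av$ has covolume $\asymp H$, Minkowski's second theorem gives $\prod r_i\asymp1/H$. We have $r_{nd}\ll1$ by compactness, and $r_d\ll r_1$ because $L^v$ is an $\mathcal O$-module. For $r\ge r_1$, the number of vectors of length at most $r$ is therefore
$$\ll\prod_i(1+r/r_i)\ll Hr^d(1+r)^{(n-1)d}.$$
This gives the second bound.

(b) The projection $w\ne0$ of $v'$ satisfies $|\mathrm Nq(w)|^{1/2}\le H(v')\sinh\operatorname{dist}([v],[v'])$. After multiplying $w$ by a suitable unit, $\|w\|^d\ll|\mathrm Nq(w)|^{1/2}$. ∎

Put $e=1$ for odd $n$ and $e=2$ for even $n$. An *admissible prime* is a totally positive $p\in\mathcal O$ that generates a prime ideal and is congruent to $1$ modulo a fixed high power of $N_0$. We keep one generator for each such ideal. The power is chosen so that $p$ has a fourth root in $F_S=\prod_{\nu\in S}F_\nu$ that is positive at the real places and congruent to $1$ modulo $N_0$ at the others. We fix these roots, and use them to define $\sqrt\ell\in(F_S^\times)^2$ for products $\ell$ of admissible primes.

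**Lemma 2.** *Let $n\ge3$ and $\tau>0$. Let $\ell=(p_1p_2)^e$ with $p_1\neq p_2$ admissible, and suppose $H=\mathrm N(\ell m_0)^{1/2}$ is large. Then $\mathcal V_\ell$ contains a set $\mathcal V_\ell^*$ of $\asymp H^{n-1}$ pairwise $\Gamma_L$-inequivalent vectors. If $n\ge4$, they can be chosen with $\mu(v)\gg_\tau H^{-(1+\tau)/n}$.*

*Proof.* We use Siegel's mass formula, combined with strong approximation for $\operatorname{Spin}(q)$, in the following form [We2, BR].

> Let $r\in\{1,2\}$ with $n+1-r\ge3$. Let $\beta$ be a nonsingular symmetric $r\times r$ matrix over $\mathcal O$, represented by $q$ at all real places, with $\beta_{11}$ totally positive. Let $\Omega=\prod\Omega_{\mathfrak p}\subset\prod L_{\mathfrak p}^r$ be compact, open and stable under the principal congruence subgroup of level $N_0$. The $r$-tuples in $V^r\cap\Omega$ with Gram matrix $\beta$ and positive first entry lie in
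> $$\asymp|\mathrm N\det\beta|^{(n-r)/2}\prod_{\mathfrak p}\alpha_{\mathfrak p}$$
> orbits of $\Gamma_L$. Here $\alpha_{\mathfrak p}$ is the density at $\beta$ of the image of Haar measure on $\Omega_{\mathfrak p}$ under the Gram map. The constants depend only on $L$ and $N_0$.

First take $r=1$ and $\beta=\ell m_0$. Impose the congruence at $N_0$ and primitivity at $p_1,p_2$; primitivity at the other primes outside $S$ is automatic. For $\mathfrak p\mid N_0$, scaling by $\sqrt\ell$ shows that $\alpha_{\mathfrak p}$ is a fixed positive number. Elsewhere, Hensel's lemma and the point count on quadrics give $\alpha_{\mathfrak p}=1+O(\mathrm N\mathfrak p^{-2})$ if $\mathfrak p\nmid\ell$, and $\alpha_{\mathfrak p}\asymp1$ if $\mathfrak p\mid\ell$. So there are $\asymp H^{n-1}$ orbits.

Now let $n\ge4$ and $Z=H^{1/n-\tau_1}$, with $\tau_1>0$ small. We discard $v$ if some nonzero $z\in L\cap v^\perp$ has $\|z\|^d\le Z$. There are $O(Z^2)$ possible values of $k=q(z)$, each with $0<|\mathrm Nk|\le Z^2$. Apply the formula to the pairs $(v,z)$, with $\beta=\operatorname{diag}(\ell m_0,k)$.

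The local density is the previous one times the average over $v$ of the density of $k$ in $L_{\mathfrak p}\cap v^\perp$, up to a bounded factor when $\mathfrak p\mid N_0$. This second density is $1+O(\mathrm N\mathfrak p^{-2})$ if $\mathfrak p\nmid N_0\ell k$, since the lattice is then unimodular of rank $n\geq4$.

It is $O(1)$ at every prime. Indeed, for $\mathfrak p\mid N_0$ the lattice has a fixed isometry class by (1), and otherwise it has a unimodular orthogonal summand of rank at least $n-1\ge3$. In both cases the Fourier transform of the density is a Gauss integral of size $O(\max(1,|b|_{\mathfrak p})^{-3/2})$, whose integral over $b$ is uniformly bounded.

The product of the densities is thus $O(Z^{\tau_1})$. The number of discarded orbits is
$$\ll Z^2(HZ)^{n-2}Z^{\tau_1}=o(H^{n-1}).$$

The dual of $L^v$ for the trace form lies in a fixed rational multiple of $L\cap v^\perp$, and it is isometric to the Euclidean dual. For the remaining $v$, Mahler's transference theorem therefore gives $r_{nd}\ll Z^{-1/d}$. Hence
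$$\mu(v)=r_1^d\gg H^{-d}Z^{nd-1}\ge H^{-1/n-nd\tau_1}.\qquad∎$$

## 3. The theta kernel

Let $G$ be $\mathrm{SL}_2(F_S)$ for odd $n$, and its metaplectic double cover for even $n$. The group $\Lambda=\mathrm{SL}_2(R)$ embeds canonically in $G$. Let $B\subset\Lambda$ be the upper triangular subgroup. Put $\mathcal H=L^2(\Lambda\backslash G)$, using genuine functions when $n$ is even.

Write $g=\mathbf n(b)\mathbf a(t)\kappa$. Here $\mathbf n(b)$ is upper unipotent, $\mathbf a(t)$ is the standard lift of $\operatorname{diag}(t,t^{-1})$, and $\kappa$ lies in the standard maximal compact subgroup $\mathbf K$. The *height* of $g$ is $\operatorname{ht}g=|t|_S$, and Haar measure is $|t|_S^{-2}\,db\,d^\times t\,d\kappa$. Let $\psi$ be the restriction to $F_S$ of the character of $\mathbb A_F/F$ equal to $\exp(\pi ib)$ at each real place.

We use the following standard facts.

**(F1) Reduction theory.** Every $\Lambda$-orbit contains a point of height at least some fixed $c_0\in(0,1)$. The set $B\backslash\{\operatorname{ht}>1\}$ injects into $\Lambda\backslash G$. We regard functions on this set as functions on $\Lambda\backslash G$, extended by zero.

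**(F2) The Weil representation** [We1, Ge]. There is a unitary action $\omega$ of $G$ on Schwartz–Bruhat functions on $V\otimes F_S$, commuting with $O(q)(F_S)$, such that
$$\omega(\mathbf n(b))\Phi(w)=\psi(bq(w))\Phi(w),\qquad\omega(\mathbf a(t))\Phi(w)=\chi(t)|t|_S^{(n+1)/2}\Phi(tw).$$
Here $|\chi|=1$, and $\chi=1$ on squares. The sum $\sum_{w\in RL}\omega(g)\Phi(w)$ is left $\Lambda$-invariant, and any subsum over an $R^\times$-stable set is left $B$-invariant. For a definite real form, the Hermite functions are eigenvectors of the rotation group in $\mathrm{SL}_2$.

**(F3) Casimir operators** [HT]. A real affine function $\mathcal C$ of the Casimir element of $G$ at $\sigma_1$ acts under $\omega$ as the Casimir element of $O(V_1)$, normalised to induce $-\Delta$ on $\mathbb H^n$.

**(F4) Hecke operators** (see [Sh, Ge] for the metaplectic case). Write $f=\sum_{m\in R}f_m$, where $f_m(\mathbf n(b)g)=\psi(mb)f_m(g)$, and set $f_m=0$ for $m\notin R$. For admissible $p$ there are commuting bounded self-adjoint operators $\mathsf T_p$ on $\mathcal H$. They commute with $G$, and with $\alpha=\mathbf a(\sqrt{p^e})$ they satisfy
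$$(\mathsf T_pf)_m(g)=\mathrm Np^{e/2}f_{mp^e}(\alpha^{-1}g)+\xi_p(m)f_m(g)+\mathrm Np^{-e/2}f_{m/p^e}(\alpha g).$$
For odd $n$, $\xi_p=0$. For even $n$, $\xi_p(m)=\pm\mathrm Np^{-1/2}\left(\frac mp\right)$, with a sign independent of $m$. These are the classical operators $T(p)$ and $T(p^2)$ respectively.

**(F5) Spectral decomposition** [Ge]. Each eigenspace of $\mathcal C$ in $\mathcal H$ lies in the discrete spectrum, and has an orthonormal basis of joint eigenvectors of the $\mathsf T_p$.

Let $T$ be large. For $x\in\mathbb H^n$ and $j\in\{1,2,3\}$ define
$$\Phi_x(w)=T^{-1/2}\exp(-\pi\|w\|_{x,T}^2)\prod_{\mathfrak p\mid N_0}1_{L_{\mathfrak p}}(w),\qquad\Phi_{j,x}=(-T^{-2}\Delta_x)^j\Phi_x,$$
$$\Theta_j(x)(g)=\sum_{w\in RL}\omega(g)\Phi_{j,x}(w).$$
The term $w=0$ vanishes, because $\omega(g)\Phi_x(0)$ does not depend on $x$. Hence $\Theta_j(x)$ and all its derivatives decay rapidly as $\operatorname{ht}g\to\infty$. So $\Theta_j$ is a smooth map $M\to\mathcal H$, and (F3) gives
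$$\mathcal C\Theta_j(x)=-\Delta_x\Theta_j(x).\tag{2}$$
Expanding in Laplace eigenfunctions of $M$ shows that $\Theta_j(x)$ lies in the closed span of the eigenvectors of $\mathcal C$ with nonnegative eigenvalues.

For $\kappa\in\mathbf K$ with rotation angle $\theta$ at $\sigma_1$, put $U=(T^2\cos^2\theta+T^{-2}\sin^2\theta)^{1/2}$. Then
$$T^{-1}\le U\le T,\qquad\int_0^{2\pi}\frac{d\theta}U\ll\frac{\log T}T.\tag{3}$$

**Lemma 3.** *(a) We have $|\omega(\kappa)\Phi_{j,x}(w)|\ll U^{-1/2}\exp(-\|w\|_{x,U}^2)$. At the finite places this function is supported in a fixed compact set.*

*(b) For $\kappa$ in a fixed neighbourhood of $1$, we have $|\omega(\kappa)\Phi_{2,x}(w)|\gg T^{-1/2}$ whenever $w'=0$, $T\le w_0\le2T$, $q(w^{(i)})\le4$ for $i\ge2$, and $w\in L_{\mathfrak p}$ for $\mathfrak p\mid N_0$.*

*Proof.* At the real places other than $\sigma_1$ the Gaussian is an eigenvector. At the finite places $1_{L_{\mathfrak p}}$ has an open stabiliser. So only $\sigma_1$ needs attention.

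There $\omega=\omega_0\otimes\omega'$ in the variables $w_0$ and $w'$. The Laplacian in $x$ acts as $\sum_iX_i^2$, where $X_i=w_0\partial_{w'_i}+w'_i\partial_{w_0}$. With $\zeta=w_0/T$,
$$T^{-1}X_i=\zeta\partial_{w'_i}+T^{-2}w'_i\partial_\zeta.$$
The factor of $\Phi_{j,x}$ at $\sigma_1$ is therefore $(\omega_0(\mathbf a(1/T))\otimes1)\Psi_j$. Here $\Psi_j$ is $\exp(-\pi\zeta^2-\pi|w'|^2)$ times a polynomial of degree at most $12$ with bounded coefficients. In this finite-dimensional space of functions,
$$\Psi_2=\zeta^4\exp(-\pi\zeta^2)\,\Delta_{w'}^2\exp(-\pi|w'|^2)+O(T^{-2}).$$

Comparing bottom rows gives $\kappa_\theta\mathbf a(1/T)=\mathbf n(b)\mathbf a(1/U)\kappa_{\theta'}$ with $\tan\theta'=T^{-2}\tan\theta$. So the absolute value to be estimated is
$$U^{-1/2}\left|\big((\omega_0(\kappa_{\theta'})\otimes\omega'(\kappa_\theta))\Psi_j\big)(w_0/U,w')\right|.$$
Both rotations preserve the finite-dimensional space above and act unitarily on it. This proves (a).

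For small $\theta$, the angle $\theta'$ is small and $U/T$ is close to $1$, uniformly in $T$. Since $\Delta_{w'}^2\exp(-\pi|w'|^2)$ is nonzero at $w'=0$, part (b) follows by continuity. ∎

**Lemma 4.** *Let $\mathcal W\subset RL\smallsetminus\{0\}$ be $R^\times$-stable and let $c_0\le Y_1<Y_2\le\infty$. Put*
$$I(\mathcal W;Y_1,Y_2)=\int_{B\backslash\{Y_1\le\operatorname{ht}\le Y_2\}}\Big|\sum_{w\in\mathcal W}\omega(g)\Phi_{j,x}(w)\Big|^2dg.$$
*If $\operatorname{dist}(x,z)\le\rho/T$, then, with $c$ depending on $\rho$,*
$$I(\mathcal W;Y_1,Y_2)\ll_\rho\int_0^{2\pi}\int_{Y_1}^{Y_2}\frac{Y^{n-1}}U\sum_{w\in\mathcal W\cap L}\exp(-cY^{2/d}\|w\|_{z,U}^2)\,\frac{dY}Y\,d\theta.$$

*Proof.* By the $S$-unit theorem, modulo $R^\times$ we may write $t=Y^{1/d}t_0$. Here $Y^{1/d}$ is placed at all real places, and $t_0$ lies in a fixed compact set with $|t_0|_S=1$. By Lemma 3, for $w\in RL$,
$$|\omega(g)\Phi_{j,x}(w)|\ll Y^{(n+1)/2}U^{-1/2}\phi(w),\qquad\phi(w)=1_{L'}(w)\exp(-cY^{2/d}\|w\|_{x,U}^2),$$
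where $L'=N_0^{-a}L$ for a fixed $a$. By Parseval's identity, the integral over $b\in R\backslash F_S$ is
$$\ll Y^{n+1}U^{-1}\sum_m\Big(\sum_{w\in\mathcal W,\ q(w)=m}\phi(w)\Big)^2.$$

We claim that each inner sum is $O(1)$. Put $s=\max(\sigma_1m,0)^{1/2}$. The equation $w_0^2=\sigma_1m+|w'|^2$ gives $\big||w_0|-s\big|\le|w'|$. Therefore
$$\|w\|_{x,U}^2\ge\tfrac12\min_\pm\|w\pm(sx,0,\dots,0)\|_{x,1}^2.$$
Gaussian sums over translates of lattices in a compact family are bounded, which proves the claim.

We may thus drop the square. Scaling by $N_0^a\in R^\times$ replaces $L'$ by $L$, and integration gives the lemma for $z=x$.

Finally, in the coordinates $(w_0/U,w'_1)$, a translation of length $r$ has matrix
$$\begin{pmatrix}\cosh r&U^{-1}\sinh r\\U\sinh r&\cosh r\end{pmatrix}.$$
By (3), this matrix and its inverse are bounded for $r\le\rho/T$. Hence $\|w\|_{x,U}\asymp_\rho\|w\|_{z,U}$. ∎

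## 4. The kernel near a rational point

Let $v\in\mathcal V$ and $H=H(v)$. From now on assume $H\le T^{1/2}$ if $n=2$, and $H\le T^{(n-2)/(n-1)}$ if $n\ge3$. Using (F1), define elements of $\mathcal H$ by
$$P_{j,v}(x)(g)=1_{\operatorname{ht}g>1}\sum_{0\ne k\in R}\omega(g)\Phi_{j,x}(kv),\qquad E_{j,v}(x)=\Theta_j(x)-P_{j,v}(x).$$
Write $P_v=P_{2,v}([v])$, and put
$$A(v)=\begin{cases}H^{-1}\log T&n=2,\\H^{1-n}T^{n-2}&n\ge3,\end{cases}\qquad D(v)=\begin{cases}1&n=2,\\\log T&n=3,\\1+H^{-1}\mu(v)^{-n}&n\ge4.\end{cases}$$

**Proposition 5.**

*(i) For fixed $v$, $P_{j,v}(x)$ depends only on $\operatorname{dist}(x,[v])$. The vector $P_v$ depends only on $q(v)$.*

*(ii) $\|P_{j,v}([v])\|^2\ll A(v)$ and $\|P_v\|^2\gg A(v)$.*

*(iii) $\|E_{j,v}(x)\|^2\ll_\rho D(v)$ whenever $\operatorname{dist}(x,[v])\le\rho/T$.*

*Proof.* (i) The first claim holds because $\omega$ commutes with the stabiliser of $v$ in $O(V_1)$. For the second, let $v\in\mathcal V_\ell$. By (1), $\ell$ is a square in $F_S$, and some $h\in O(q)(F_S)$ preserving $L_{\mathfrak p}$ for all $\mathfrak p\mid N_0$ maps $\sqrt\ell\,v_0$ to $v$. Then $\Phi_{j,[v]}=\Phi_{j,x_0}\circ h^{-1}$, so
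$$\omega(g)\Phi_{j,[v]}(kv)=\omega(g)\Phi_{j,x_0}(k\sqrt\ell\,v_0).\tag{4}$$

For (ii) and (iii) we need an elementary estimate. Let $s_1,\dots,s_d>0$ have product $s$, and let $y\in\mathbb R^d$. Then
$$\sum_{k\in\mathfrak a}\exp\Big(-c\sum_is_i^2(\sigma_ik+y_i)^2\Big)\ll1+\frac1s.\tag{5}$$
If $y=0$ and the term $k=0$ is omitted, the bound is $O(1/s)$. To see both, multiply $k$ by a unit to reduce to the case $s_i\asymp s^{1/d}$. On a line parallel to $v$, the form $Y^{2/d}\|\cdot\|_{[v],U}^2$ has this shape with $s=HY/U$.

(ii) For $J\ge1$ let $\mathcal W_J=\{kv:k\in R,\ |k|_S\ge J\}$. Thus $\mathcal W_1=Rv\smallsetminus\{0\}$. If $kv\in\mathcal W_J\cap L$, then $k\in\mathfrak a$ and $|\mathrm Nk|\gg J$. In Lemma 4, apply AM–GM to half of the exponent and the bound $O(1/s)$ to the other half. Since $U\le T$, we get
$$I(\mathcal W_J;Y_1,Y_2)\ll_\rho\frac1H\int_{Y_1}^{Y_2}Y^{n-2}\exp\big(-c(JHY/T)^{2/d}\big)\frac{dY}Y.\tag{6}$$
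Taking $J=Y_1=1$ and $Y_2=\infty$ gives the upper bound.

For the lower bound, note that the terms $k$ and $-k$ of $P_v$ are equal, and terms with different $k^2$ are orthogonal in $b$. Unfolding the units gives
$$\|P_v\|^2\gg\sum_{k\in(R\smallsetminus0)/R^\times}|k|_S^{1-n}\int_{\mathbf K}\int_{t\in F_S^\times,\ |t|_S>|k|_S}|t|_S^{n-1}\,|\omega(\kappa)\Phi_{2,[v]}(tv)|^2\,d^\times t\,d\kappa.$$
Restrict $t$ to be a unit at the finite places, with $t_1\sqrt{\sigma_1q(v)}\in[T,2T]$ and $t_i\sqrt{\sigma_iq(v)}\in[1,2]$ for $i\ge2$. Lemma 3(b) gives
$$\|P_v\|^2\gg\frac{T^{n-2}}{H^{n-1}}\sum_{|k|_S<T/H}|k|_S^{1-n}.$$
The sum runs over all nonzero ideals of $R$ of norm less than $T/H$. It is at least $1$, and it is $\gg\log T$ when $n=2$.

(iii) By (F1) and the primitivity of $v$,
$$\|E_{j,v}(x)\|^2\ll I(\mathcal W_1;c_0,1)+I(RL\smallsetminus Fv;c_0,\infty).$$
The first term is $O_\rho(1)$ by (6). In the second, apply Lemma 4 with $z=[v]$ and group the vectors by their nonzero projection to $L^v$. Each fibre is a translate of $\mathfrak av$. By (5) and (3), the second term is
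$$\ll_\rho\int_0^{2\pi}\!\!\int_{c_0}^\infty\frac{Y^{n-1}}U\Big(1+\frac U{HY}\Big)\vartheta_v(Y)\frac{dY}Yd\theta\ \ll\ \int_{c_0}^\infty\Big(\frac{Y^{n-1}\log T}T+\frac{Y^{n-2}}H\Big)\vartheta_v(Y)\frac{dY}Y.$$

For $n\ge4$, use $\vartheta_v(Y)\ll(Y\mu(v))^{-n}$ and $T^{-1}\log T\ll1/H$. The integral is $O(H^{-1}\mu(v)^{-n})$.

For $n\le3$, Lemma 1 gives $\vartheta_v(Y)\ll\min\{H/Y,(H/Y)^n\}$. If $n=2$, the integral is $\ll1+HT^{-1}\log^2T\ll1$. If $n=3$, it is $\ll\log(2H)+H^2T^{-1}\log T\ll\log T$. ∎

## 5. From large values to nodal domains

For $0<\eta<1$, let $\Pi$ be the orthogonal projection of $\mathcal H$ onto the closed sum of the eigenspaces $\{\mathcal C=\lambda^2\}$ with $\eta T\le\lambda\le T/\eta$. By (2),
$$\|(1-\Pi)\Theta_2(x)\|\le\eta^2\big(\|\Theta_1(x)\|+\|\Theta_3(x)\|\big).$$
Apply Proposition 5 at $x=[v]$, where its constants do not depend on $\eta$. This gives
$$\|(1-\Pi)P_v\|\ll\eta^2A(v)^{1/2}+D(v)^{1/2}.$$
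We can therefore fix $\eta,c_1>0$ such that
$$D(v)\le c_1A(v)\quad\Longrightarrow\quad\|(1-\Pi)P_v\|\le\tfrac1{10}\|P_v\|.\tag{7}$$

By (F5), $\Pi\mathcal H$ has an orthonormal basis $\mathcal F$ of joint eigenvectors of $\mathcal C$ and the $\mathsf T_p$. For $f\in\mathcal F$ with $\mathcal Cf=\lambda_f^2f$, put
$$u_f(x)=\langle\Theta_2(x),f\rangle.$$
By (2), this is a complex-valued function on $M$ with $-\Delta u_f=\lambda_f^2u_f$, and $\lambda_f\asymp T$.

Let $\varphi_\lambda(r)$ be the radial eigenfunction on $\mathbb H^n$ with eigenvalue $\lambda^2$ and $\varphi_\lambda(0)=1$. As $\lambda\to\infty$,
$$\varphi_\lambda(s/\lambda)\to\Gamma(n/2)(2/s)^{n/2-1}J_{n/2-1}(s),$$
and the limit takes negative values. Fix $s_0>0$ and $0<\varepsilon_0\le1/4$ such that $\varphi_\lambda(s_0/\lambda)\le-4\varepsilon_0$ for large $\lambda$. With $z=[v]$, define
$$\operatorname{err}(f,v)=|u_f(z)-\langle P_v,f\rangle|+\sup_{\operatorname{dist}(x,z)\le s_0/\lambda_f}\big|u_f(x)-u_f(z)\varphi_{\lambda_f}(\operatorname{dist}(x,z))\big|.$$
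Call the pair $(f,v)$ *good* if $\operatorname{err}(f,v)<\varepsilon_0|\langle P_v,f\rangle|$.

**Lemma 6.** *(a) $\sum_{f\in\mathcal F}\operatorname{err}(f,v)^2\ll D(v)$.*

*(b) If $(f,v)$ is good, then $\operatorname{Re}u_f$ or $\operatorname{Im}u_f$ has a nodal domain inside the ball of radius $s_0/\lambda_f$ about $[v]$.*

*Proof.* (a) The first term of $\operatorname{err}$ is $|\langle E_{2,v}(z),f\rangle|$. Bessel's inequality and Proposition 5(iii) bound its contribution.

Let $h_f$ be the function inside the supremum. By the mean value property, $h_f$ is $u_f$ minus its average over rotations about $z$. By Proposition 5(i), it is therefore also the nonradial part of $x\mapsto\langle E_{2,v}(x),f\rangle$.

Let $\mathcal B$ be the ball about $z$ of radius $2s_0/(\eta T)$. Since $h_f$ is an eigenfunction of frequency $\asymp T$, the rescaled interior elliptic estimate gives
$$\sup_{\operatorname{dist}(x,z)\le s_0/\lambda_f}|h_f|^2\ll\frac1{\operatorname{vol}\mathcal B}\int_{\mathcal B}|h_f|^2\le\frac1{\operatorname{vol}\mathcal B}\int_{\mathcal B}|\langle E_{2,v}(x),f\rangle|^2dx.$$
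The last step holds because taking the nonradial part is an orthogonal projection in $L^2(\mathcal B)$. Sum over $f$, and apply Bessel's inequality and Proposition 5(iii) again.

(b) We have $|u_f(z)|\ge\frac34|\langle P_v,f\rangle|$. So one of the functions $u=\pm\operatorname{Re}u_f,\ \pm\operatorname{Im}u_f$ satisfies $u(z)\ge\frac12|\langle P_v,f\rangle|>0$. On the sphere of radius $s_0/\lambda_f$ about $z$,
$$u\le-4\varepsilon_0u(z)+2\varepsilon_0u(z)<0.$$
The nodal domain containing $z$ lies inside this sphere. ∎

**Proof of Theorem 2 for $\Gamma\subset\Gamma_L$.** Let $n=2$. Choose a closed ball $W_0\subset\mathbb H^2$ that embeds in $W$. Choose a compact box $\Omega\subset\bigoplus V_i$ with nonempty interior, whose vectors have first component in the open positive cone over $W_0$ and all other components nonzero. Put $Z^d=c_2\log T$, with $c_2>0$ small and fixed.

The set $\mathcal V\cap Z\Omega$ has $\gg Z^{3d}$ elements, by the usual sieve for primitive vectors. Indeed, for $\mathfrak p\nmid N_0$ the lattice $\mathfrak pL$ has $O(Z^{3d}\mathrm N\mathfrak p^{-3})$ nonzero vectors in $Z\Omega$, and $\prod(1-\mathrm N\mathfrak p^{-3})>0$.

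The form $q$ takes $O(Z^{2d})$ values on this set. So some value is taken on a subset $\mathcal V^*$ of size $\gg Z^d$. The vectors in $\mathcal V^*$ give distinct points of $W$. They all have the same $P_v=P$, and they satisfy $H(v)\asymp Z^d$ and $A(v)\asymp1/c_2$.

For small $c_2$, (7) gives $\sum_{f\in\mathcal F}|\langle P,f\rangle|^2\gg1/c_2$. For each $v\in\mathcal V^*$, Lemma 6(a) shows that the $f$ with $(f,v)$ not good contribute $O(1)$ to this sum. For small $c_2$ this is at most half of the sum. Averaging over $v$, we find one $f$ that is good for at least half of $\mathcal V^*$.

By Lemma 1, the corresponding points of $M$ are $\gg(\log T)^{-2}$ apart, so the balls in Lemma 6(b) are disjoint. Hence $\operatorname{Re}u_f$ or $\operatorname{Im}u_f$ has $\gg\log T$ nodal domains in $W$. ∎

## 6. Proof of Theorem 1 for $\Gamma\subset\Gamma_L$

Let $n\ge3$ and fix a small $\tau>0$. Define $X$ by $X^e=T^{(n-2)/(n-1)-\tau}$. Let $\mathcal P$ be the set of admissible primes with norm in $[X,2X]$. By the prime ideal theorem for ray classes, $|\mathcal P|\gg X/\log X$.

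We use the vectors $v\in\mathcal V_\ell^*$ of Lemma 2, where $\ell=(p_1p_2)^e$ with distinct $p_1,p_2\in\mathcal P$. They satisfy
$$H(v)\asymp X^e,\qquad A(v)\asymp T^{(n-1)\tau},\qquad D(v)\ll T^\tau=o(A(v)).\tag{8}$$

**Step 1: truncation.** Put $J=\log T$. For $\ell$ of the form $1$, $p^e$, $p^{2e}$ or $(p_1p_2)^e$, with primes in $\mathcal P$, define
$$Q_1(g)=1_{\operatorname{ht}g>T/J}\sum_{k\in R,\ 0<|k|_S<J}\omega(g)\Phi_{2,x_0}(kv_0),\qquad Q_\ell(g)=\mathrm N\ell^{-1/2}Q_1(\mathbf a(\sqrt\ell)g).$$
These functions are left $B$-invariant. They are supported at heights greater than $T/(J\sqrt{\mathrm N\ell})>1$, so they define elements of $\mathcal H$. A change of variable in $t$ gives $\|Q_\ell\|=\|Q_1\|$.

Let $v\in\mathcal V_\ell$. By (4) and (F2), the function $\mathrm N\ell^{-(n-1)/4}Q_\ell$ is obtained from $P_v$ by deleting the terms with $|k|_S\ge J$ and the heights at most $T/(J\sqrt{\mathrm N\ell})$. By (6), each deleted part has squared norm $\ll A(v)J^{2-n}$. Thus
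$$\|P_v-\mathrm N\ell^{-(n-1)/4}Q_\ell\|^2\ll A(v)/J.\tag{9}$$
Taking $v=v_0$ and using (7), we get, for large $T$,
$$\|Q_1\|^2\asymp T^{n-2},\qquad\|(1-\Pi)Q_1\|^2\le\tfrac1{32}\|Q_1\|^2.\tag{10}$$

**Step 2: Hecke relations.** For any $f\in\mathcal H$ put $f_m^{[\ell]}(g)=\mathrm N\ell^{1/2}f_{m\ell}(\mathbf a(\sqrt\ell)^{-1}g)$. Let $(Q_1)_m$ denote the Fourier coefficients of $Q_1$ as a function on $B\backslash G$. Parseval's identity and the same change of variable give
$$\langle f,Q_\ell\rangle=\int_{B\backslash G}\sum_mf_m^{[\ell]}\,\overline{(Q_1)_m}\,dg.$$
Only the indices $m=k^2m_0$ with $0<|k|_S<J$ occur. They are prime to every $p\in\mathcal P$, and $\xi_p(m)=\xi_p(m_0)$. By (F4),
$$(\mathsf T_pf)_m^{[\ell]}=f_m^{[\ell p^e]}+\xi_p(m\ell)f_m^{[\ell]}+f_m^{[\ell/p^e]},$$
where the last term vanishes if $p\nmid\ell$. The middle coefficient is $\xi_p(m_0)$ if $p\nmid\ell$, since $\ell$ is a square when $n$ is even. It is $0$ if $p\mid\ell$.

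Put $\mathsf B_p=\mathsf T_p-\xi_p(m_0)$. Since $\mathsf T_p$ is self-adjoint, we obtain, for $p_1\neq p_2$,
$$\mathsf B_pQ_1=Q_{p^e},\qquad\mathsf B_p^2Q_1=Q_{p^{2e}}+Q_1-\xi_p(m_0)Q_{p^e},\qquad\mathsf B_{p_1}\mathsf B_{p_2}Q_1=Q_{(p_1p_2)^e}.\tag{11}$$

**Step 3: many Hecke eigenvalues are not small.** By (11), the spectral measure of $\mathsf B_p$ at $Q_1/\|Q_1\|$ has second moment $1$ and fourth moment at most $9$. By the Paley–Zygmund inequality, it gives mass at least $(3/4)^2/9=1/16$ to $\{|\beta|\ge1/2\}$.

For $f\in\mathcal F$ write $\mathsf B_pf=\beta_f(p)f$ and $\nu(f)=|\langle Q_1,f\rangle|^2/\|Q_1\|^2$. Then $\sum_f\nu(f)\le1$. Since $\Pi$ commutes with $\mathsf B_p$, (10) gives
$$\sum_{f:\ |\beta_f(p)|\ge1/2}\nu(f)\ge\frac1{32}\qquad(p\in\mathcal P).$$
Let $\pi_f$ be the proportion of $p\in\mathcal P$ with $|\beta_f(p)|\ge1/2$. Then $\sum\nu(f)\pi_f\ge2^{-5}$, and Cauchy–Schwarz gives $\sum\nu(f)\pi_f^2\ge2^{-10}$.

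Now weight $f$ by $\nu$, choose distinct $p_1,p_2\in\mathcal P$ uniformly, and then choose $v\in\mathcal V^*_\ell$ uniformly, where $\ell=(p_1p_2)^e$. The event
$$|\beta_f(p_1)|\ge\tfrac12\quad\text{and}\quad|\beta_f(p_2)|\ge\tfrac12\tag{12}$$
has measure at least $2^{-10}-o(1)$.

**Step 4: one eigenfunction is good at many points.** Put
$$r(f,v)=|\langle P_v-\mathrm N\ell^{-(n-1)/4}Q_\ell,f\rangle|.$$
Suppose that (12) holds and $(f,v)$ is not good. By (11),
$$\tfrac14\mathrm N\ell^{-(n-1)/4}|\langle Q_1,f\rangle|\le|\langle P_v,f\rangle|+r(f,v)\le\varepsilon_0^{-1}\operatorname{err}(f,v)+r(f,v).$$
By (10), this implies
$$\nu(f)\ll\frac{\operatorname{err}(f,v)^2+r(f,v)^2}{A(v)}.$$
For each $v$, Lemma 6(a), (9) and Bessel's inequality show that these $f$ have total weight $\ll D(v)/A(v)+1/J$. By (8) this is $o(1)$, uniformly in $v$.

The good pairs therefore have measure at least $2^{-11}$ for large $T$. Since $\sum\nu(f)\le1$, some single $f$ is good with probability at least $2^{-11}$ over $(p_1,p_2,v)$. By Lemma 2, the number of vectors that are good for this $f$ is
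$$\gg|\mathcal P|^2X^{e(n-1)}\gg\frac{(X^e)^{n-1+2/e}}{\log^2T}\ge\frac{T^{\delta_n-(n+1)\tau}}{\log^2T}.\tag{13}$$
Here we used $\delta_n=(n-1+2/e)\frac{n-2}{n-1}$.

**Step 5: the domains are distinct.** Suppose $\gamma[v]=[v']$ with $\gamma\in\Gamma$, $v\in\mathcal V_\ell^*$ and $v'\in\mathcal V_{\ell'}^*$. By primitivity, $\gamma v=kv'$ with $k\in R^\times$. Then $\ell R=\ell'R$, so $\ell=\ell'$ and $k^2=1$. Positivity gives $k=1$, and hence $v=v'$.

So our vectors give distinct points of $M$. By Lemmas 1 and 2, their mutual distances are $\gg(X^e)^{-2}$ if $n=3$, and $\gg(X^e)^{-1-(1+\tau)/n}$ if $n\ge4$. In both cases this is $\gg T^{-1+c}$; for $n\geq4$ we use $(n-2)(n+1)<n(n-1)$.

The balls in Lemma 6(b) are therefore disjoint. One of $\operatorname{Re}u_f$ and $\operatorname{Im}u_f$ has a nodal domain in at least half of the balls counted by (13). Choosing $\tau<\varepsilon/(n+1)$ completes the proof. ∎

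## 7. The whole commensurability class

Let $\Gamma$ be commensurable with $\Gamma_L$. Put $\Gamma_0=\Gamma\cap\Gamma_L$ and write $\Gamma=\bigsqcup_i\Gamma_0\gamma_i$, with $\gamma_1=1$.

Every finite-index subgroup of $\Gamma_L$ spans $\operatorname{End}_F(V)$, so each $\gamma_i$ normalises this algebra. By the Skolem–Noether theorem, $\gamma_i$ is induced by an $F$-rational similitude $g_i$ of $q$. Take $g_1=1$, and scale the others so that they preserve positivity and $g_iL\subset L$.

Choose $N_0$ so that $g_iRL=RL$ and so that the conditions of §2 hold for every base vector $g_iv_0$. If $v\in\mathcal V_\ell$, then $g_iv$ lies in the set $\mathcal V_\ell$ formed with base vector $g_iv_0$. Moreover $H(g_iv)\asymp H(v)$ and $\mu(g_iv)\asymp\mu(v)$.

Now replace $\Theta_j(x)$ by the $\Gamma$-invariant kernel $\sum_i\Theta_j(\gamma_ix)$, and replace $P_{j,v}(x)$ by $\sum_iP_{j,g_iv}(\gamma_ix)$. Replace $Q_\ell$ by the sum of the functions $Q_\ell$ formed with the base vectors $g_iv_0$. Then (2), Proposition 5(i) and all the upper bounds hold term by term. Two points remain to be checked.

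*The lower bound in Proposition 5(ii).* Its proof used only elements $\kappa$ whose finite components fix the functions $1_{L_{\mathfrak p}}$. For such $\kappa$, the terms $\omega(g)\Phi_{2,[g_iv]}(kg_iv)$ with a given value of $q(kg_iv)$ have the same archimedean factor. Their finite factors are nonnegative up to a common phase. So the new terms can only increase the absolute value of each Fourier coefficient.

*The relations (11).* The new Fourier indices $k^2q(g_iv_0)$ are prime to every $p\in\mathcal P$. They also satisfy $\xi_p(k^2q(g_iv_0))=\xi_p(m_0)$. For odd $n$ both sides vanish. For even $n$, $\dim V$ is odd, so the multiplier of $g_i$ is a square.

Sections 5 and 6 therefore apply on $\Gamma_0\backslash\mathbb H^n$, with $W$ replaced by its preimage, and they now produce $\Gamma$-invariant eigenfunctions. Each nodal domain on $M$ has at most $[\Gamma:\Gamma_0]$ nodal domains above it. This proves Theorems 1 and 2. ∎
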